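\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\def\q{\mathbb{Q}}
\def\r{\mathbb{R}}
\def\f{\mathbb{F}}
\def\Hom{\textup{Hom}}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Ex}[Th]{Example}
\newtheorem{Rem}[Th]{Remark}
\begin{document}
\title{Koszul Complexes, Cartesian Powers and the Cohomology of Fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A theorem of Gromov \cite[\S 4]{Gromov} states that, for $n<N/2$, every continuous real function on the torus $T^N$ has a level set $F$ for which the restriction map $H^n(T^N)\to H^n(F)$ has rank at least $(1-2n/N)\binom Nn$. Thus, in a fixed degree, one level set carries almost all the cohomology of a large torus. Gromov posed the problem of estimating this rank, the \emph{cohomological width}, for maps to $\r^q$ and for other products in place of the torus.

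The cup product argument of Lusternik and Schnirelmann shows that a class $\omega$ with $\omega^{q+1}\ne0$ survives on some fibre, but the fibre depends on $\omega$. Gromov's argument for $q=1$ gets around this by using the fact that level sets separate. For $q\geq 2$, the closest earlier work we know is that of Alagalingam \cite{Alagalingam}. He obtained the sharp bound $N-q$ in degree one for maps from $T^N$ to $q$-manifolds. He also proved a rational analogue, in the lowest degree, for products of odd spheres whose dimension is large compared with the number of factors.

In this note we solve Gromov's problem asymptotically, in each fixed degree, for the powers of an arbitrary connected finite complex $X$ and for every $q$. We show that any continuous map from $X^N$ to a $q$-dimensional space has a fibre $F$ with
$$\textup{rank}\big(H^n(X^N,k)\to \check H^n(F,k)\big)\ \ge\ \Big(1-\frac{C}{N}\Big)\dim H^n(X^N,k),$$
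where $C$ is independent of $N$, the map and the target. The order $1/N$ cannot be improved in general. If the field $k$ has positive characteristic, there is no hypothesis on $X$ or $n$. In characteristic zero we assume either that $n$ is a multiple of the lowest positive degree in $H^*(X,k)$, or that $X$ is simply connected and formal. We do not determine the best constant $C$.

The proof is a filling argument over the skeleta of a nerve, as in \cite{Gromov,Alagalingam} and in the classical method of acyclic carriers. The new ingredient is the choice of carriers. They are products of boundedly many factors of $X^N$, with coefficients in the Koszul complex of boundedly many classes that vanish on a given fibre.

\section{Koszul Complexes of Cohomology Classes}\label{sec-koszul}

We will need homology with coefficients in a complex of sheaves, on the level of chains. Finite posets provide a convenient setting.

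For a finite poset $P$, write $H^*(P)$ for the cohomology of its order complex with coefficients in a field $k$. We identify a finite regular cell complex with its poset of cells. Maps of posets are order preserving.

A \emph{system} on $P$ is a covariant functor from $P$ to bounded complexes of finite dimensional $k$-vector spaces. Let $D(P)$ be the derived category of systems. Tensor products and pull-backs are formed pointwise, so they are exact. The constant system is denoted by $k$. Call $F\subset P$ \emph{closed} if $s\le t\in F$ implies $s\in F$. In this case $k$ has a quotient $k_F$, equal to $k$ on $F$ and to $0$ elsewhere.

For a system $M$, let $C_*(P,M)$ be the total complex formed from the spaces
$$\bigoplus_{s_0<\cdots<s_j}M(s_0)$$
with the simplicial boundary operator, and let $H_*(P,M)$ be its homology. This complex computes the derived colimit of $M$, and it is exact in $M$. A map $g:Q\to P$ induces a chain map $C_*(Q,g^*M)\to C_*(P,M)$. We omit $g^*$ when $g$ is an inclusion.

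The standard description of derived limits and colimits (see \cite[Appendix II]{GZ}) and the Eilenberg--Zilber theorem give natural isomorphisms
\begin{align}
\Hom_{D(P)}(k,k_F[n])&\cong H^n(F),\label{ext}\\
\Hom_{D(P)}(M,k[j])&\cong H_j(P,M)^*,\label{dual}\\
H_*(P\times Q,M\boxtimes M')&\cong H_*(P,M)\otimes H_*(Q,M').\label{kunneth}
\end{align}
In (\ref{ext}), the quotient map $k\to k_F$ induces restriction from $P$ to $F$.

In particular, a class $\omega\in H^n(P)$ is a morphism $k[-n]\to k$. By a \emph{Koszul complex} of $\omega$ we mean a system $M$ together with a chain map $k\to M$, called the unit, which fits into a distinguished triangle
$$k[-n]\xrightarrow{\ \omega\ }k\longrightarrow M\longrightarrow k[1-n].$$
Any two Koszul complexes of $\omega$ are isomorphic in $D(P)$, compatibly with their units. Moreover, $g^*M$ is a Koszul complex of $g^*\omega$.

\begin{Prop}\label{augment}
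If $\omega$ restricts to zero on a closed subset $F$, then $\omega$ has a Koszul complex $M$ with a chain map $M\to k_F$ whose composite with the unit is the quotient map.
\end{Prop}

\begin{proof}
Let $J$ be the kernel of $k\to k_F$. By (\ref{ext}), $\omega$ lifts to a morphism $k[-n]\to J$. Represent the lift by a chain map $L\to J$, where $L$ is a bounded projective resolution of $k[-n]$. Let $M$ be the mapping cone of $L\to k$. Since $L\to k\to k_F$ is zero, the quotient map extends to $M$.
\end{proof}

\begin{Prop}\label{vanish}
Let $Q$ be connected, with base point $*$. Let $\theta_1,\dots,\theta_w$ be homogeneous classes on $P\times Q$ pulled back from $P$, and let $\omega$ be the pull-back of a nonzero class in $H^n(Q)$. Let $M_1,\dots,M_w,M$ be Koszul complexes of these classes, and put $R=M_1\otimes\cdots\otimes M_w$. Then the map
$$H_*(P\times\{*\},R)\to H_*(P\times Q,R\otimes M)$$
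induced by the inclusion and the unit of $M$ is zero.
\end{Prop}

\begin{proof}
The assertion does not depend on the choice of Koszul complexes. So we may assume that $R$ is pulled back from $P$, and that $M$ is pulled back from a Koszul complex $M_0$ of a nonzero class $\omega_0$ on $Q$. By (\ref{kunneth}), it suffices to show that $H_0(Q,k)\to H_0(Q,M_0)$ is zero.

The preceding map in the long exact sequence is $H_0(Q,k[-n])\to H_0(Q,k)=k$. By (\ref{dual}), its transpose sends $1$ to $\omega_0\neq 0$. Hence it is surjective, which proves the claim.
\end{proof}

\section{Remarks on Cartesian Powers}\label{sec-powers}

We now show that any large subspace of $H^n(X^N)$ contains a class to which Proposition \ref{vanish} applies after a suitable pull-back. In this section $k$ is $\q$ or $\f_p$.

Let $X$ be a connected finite simplicial complex with a base vertex, and let $d$ be the least positive integer with $H^d(X)\ne0$. (If there is none, there is nothing to prove.) Fix $r\ge d$ and put $b=\dim H^{\le r}(X)$. All constants below may depend on $r$, $b$ and the characteristic of $k$. They do not depend on $N$ or on the triangulation.

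Consider the ways of writing a positive integer $n$ as
\begin{equation}\label{decomp}
n=e_1+\cdots+e_m,\qquad e_j>0,\quad H^{e_j}(X)\ne0 .
\end{equation}
If there are none, then $H^n(X^N)=0$ for all $N$, and we disregard $n$. Otherwise let $m(n)$ be the largest possible $m$. By the K\"unneth formula, $\dim H^n(X^N)$ is a polynomial in $N$ of degree $m(n)$. We call $e$ \emph{essential} for $n$ if it occurs in a sum (\ref{decomp}) of length $m(n)$.

We call $n$ \emph{admissible} if at least one of the following holds:

\medskip\noindent
(a) $k$ has positive characteristic;

\noindent
(b) $d$ divides $n$;

\noindent
(c) $X$ is simply connected and rationally formal.

\begin{Prop}\label{spherical}
Let $k=\q$. After subdivision, $X$ is a subcomplex of a finite complex $X'$ such that $H_*(X)\to H_*(X')$ is an isomorphism, and $H_e(X')$ is spanned by spherical classes whenever $e$ is essential for an admissible $n$.
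\end{Prop}

\begin{proof}
If $d$ divides $n$, the only essential degree is $d$. So if $d=1$, we can take $X'=X$.

Suppose $d\geq2$. If $X$ is simply connected, take $X'=X$ again. If not, attach finitely many $2$-cells to obtain a simply connected complex $X_1$. Since $H_1(X)=0$, the map $\pi_2(X_1)\otimes\q=H_2(X_1)\to H_2(X_1,X)$ is onto. Attach $3$-cells along spheres whose images form a basis of $H_2(X_1,X)$. The resulting complex $X'$ is simply connected and has the rational homology of $X$. The rational Hurewicz theorem shows that $H_d(X')$ is spanned by spherical classes, which settles case (b).

In case (c), the maximality of $m(n)$ implies that $H^e(X)$ contains no nonzero decomposable class when $e$ is essential. The minimal model of a formal space is the bigraded model of its cohomology, whose generators include a basis of the indecomposables \cite{HS}. Hence $H^e(X)\to\Hom(\pi_e(X),\q)$ is injective, as required.
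\end{proof}

When $k=\f_p$, put $X'=X$. In both cases we identify the cohomology of $X^N$ with that of $X'^N$. For $A\subset\{1,\dots,N\}$, let $X^A\subset X^N$ be the subproduct in which all coordinates outside $A$ equal the base point. Define $X'^A$ in the same way.

Choose a homogeneous basis of $\bigoplus_{0<i\le r}H^i(X)$, and call its elements \emph{letters}. For a letter $x$, let $x^{(i)}$ be its pull-back from the $i$-th factor. A \emph{monomial} is a product $x_1^{(i_1)}\cdots x_j^{(i_j)}$ with distinct indices, and $\{i_1,\dots,i_j\}$ is its \emph{support}. Taken up to sign, the monomials of degree $n\le r$ form a basis of $H^n(X^N)$. Their supports have at most $m(n)$ elements.

The next proposition constructs one factor of the poset $Q$ we are looking for. In positive characteristic, the proof is the Chevalley--Warning argument on the Boolean cube (cf. \cite{AF,CFS}).

\begin{Prop}\label{step}
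For all positive integers $D$ and $c'$ there is an integer $c$ with the following property. Suppose we are given:
\begin{itemize}
\item a map $h:P\to X'^A$, and a set $S$ of $c$ indices disjoint from $A$;
\item classes $\theta_1,\dots,\theta_w\in H^{\le r}(X'^N)$, where $wb\dim H^{\le r}(P)\le D$;
\item a letter $x$ whose degree $e$ is essential for an admissible $n$;
\item linearly independent linear forms $\ell_1,\dots,\ell_c$ on $k^S$.
\end{itemize}
Then there are a connected based poset $Q$ with $\dim H^{\le r}(Q)\le b$, a based map $g:Q\to X'^S$, a class $\alpha\in H_e(Q)$ and a vector $a\in k^S$ such that:

\medskip\noindent
$(1)$ each class $(h\times g)^*\theta_\nu$ on $P\times Q$ is pulled back from $P$;

\medskip\noindent
$(2)$ for $i\in S$, we have $\langle g^*x^{(i)},\alpha\rangle=a_i$, and $\langle g^*y^{(i)},\alpha\rangle=0$ for all letters $y\ne x$;

\medskip\noindent
$(3)$ at least $c'$ of the numbers $\ell_1(a),\dots,\ell_c(a)$ are nonzero.
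\end{Prop}

\begin{proof}
Let $\xi\in H_e(X')$ be the element of the dual basis corresponding to $x$.

First let $k=\q$, and take $c=c'+D$. For $a\in\q^S$, put $\hat a=\sum a_i\xi^{(i)}\in H_e(X'^S)$, where $\xi^{(i)}$ is the copy of $\xi$ in the $i$-th factor. The equations
$$\langle\theta_\nu,h_*\beta\times\hat a\rangle=0\qquad(1\le\nu\le w,\ \ \beta\in H_{\le r}(P))$$
define a subspace of $\q^S$ of codimension at most $D$. At least $c'$ of the given forms remain independent on this subspace, so it contains a vector $a$ satisfying (3).

By Proposition \ref{spherical}, after multiplying $a$ by a positive integer we can represent $\hat a$ by a based map $S^e\to X'^S$. Approximate its coordinates simplicially on a common triangulation $Q$ of $S^e$, and let $\alpha$ be the fundamental class. Then (2) holds, and the equations above give (1).

Now let $k=\f_p$. Take $Q=X$ and $\alpha=\xi$. For $a\in\{0,1\}^S$, let $g_a:X\to X^S$ have $i$-th coordinate the identity if $a_i=1$, and the base point if $a_i=0$. Then (2) holds for every $a$.

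The pull-back by $g_a$ of a monomial is the product of its letters, multiplied by the $a_i$ with $i$ in its support. Hence the coordinates of the classes
$$(h\times g_a)^*\theta_\nu-(h\times g_0)^*\theta_\nu\in H^{\le r}(P\times X)$$
form a list of at most $D$ polynomials $\phi_\mu(a)$. They have degree at most $r$ and vanish at $0$. Any common zero in $\{0,1\}^S$ satisfies (1).

The common zeros are the points where $\Phi=\prod_\mu(1-\phi_\mu^{p-1})$ is nonzero. On the cube, $\Phi$ agrees with a multilinear polynomial of degree at most $\Delta=(p-1)rD$, which is nonzero since $\Phi(0)=1$. Choose a term of maximal degree in it. However we fix the variables outside this term, the resulting multilinear polynomial is nonzero. So there are at least $2^{c-\Delta}$ common zeros.

On the other hand, $a\mapsto(\ell_1(a),\dots,\ell_c(a))$ is injective, and at most $(cp)^{c'}$ vectors of $\f_p^c$ have fewer than $c'$ nonzero entries. It therefore suffices to choose $c$ with $2^{c-\Delta}>(cp)^{c'}$.
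\end{proof}

\begin{Prop}\label{test}
For all $t\geq0$ and $w\geq1$ there are constants $s(t,w)$ and $C(t,w)$ with the following property. Let $T$ be a set of at most $t$ indices, and let $\Theta$ be a list of at most $w$ homogeneous classes in $H^{\le r}(X^N)$. Let $n\le r$ be admissible, and let $K\subset H^n(X^N)$ be a subspace with
$$\dim K>C(t,w)\,N^{m(n)-1}.$$
Then there are a set $S$ of at most $s(t,w)$ indices disjoint from $T$, a connected based poset $Q$, a based map $g:Q\to X'^S$ and a class $\omega\in K$ such that, after pulling back by
$$\textup{id}\times g:X'^T\times Q\to X'^N,$$
each member of $\Theta$ comes from $X'^T$, while $\omega$ comes from a nonzero class on $Q$.
\end{Prop}

\begin{proof}
Put $m=m(n)$ and $D=wb^{t+r+1}$. Let $c_m=1$, and let $c_{j-1}$ be the integer that Proposition \ref{step} provides for $D$ and $c_j$. We will show that
$$s=c_0+\cdots+c_{m-1},\qquad C=(t+m)b^m+(bm)^m\,mc_0$$
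suffice. Since $m\le r$, we can then take the maxima over $m$.

We first pass from $K$ to a space of multilinear forms. At most $(t+m)b^mN^{m-1}$ monomials of degree $n$ have a support which meets $T$ or has fewer than $m$ elements. Let $K'\subset K$ consist of the classes involving none of these monomials. Then
$$\dim K'>(bm)^m\,mc_0\,N^{m-1}.$$
Choose $\dim K'$ monomials whose coefficients are linearly independent functions on $K'$, and write each with increasing indices. At least a fraction $b^{-m}$ of them have the same sequence of letters $x_1,\dots,x_m$. The degrees of these letters are essential for $n$.

Distribute the indices outside $T$ independently and uniformly among sets $I_1,\dots,I_m$. A given one of these monomials has its $j$-th index in $I_j$ for all $j$ with probability $m^{-m}$. Fix a distribution for which this happens for at least $(bm)^{-m}\dim K'$ of them. For $\omega\in K'$, define a multilinear form on $k^{I_1}\times\cdots\times k^{I_m}$ by
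$$f_\omega(a^1,\dots,a^m)=\sum_{i_1\in I_1,\dots,i_m\in I_m}\omega_{i_1\dots i_m}\,a^1_{i_1}\cdots a^m_{i_m},$$
where $\omega_{i_1\dots i_m}$ is the coefficient of $x_1^{(i_1)}\cdots x_m^{(i_m)}$ in $\omega$. These forms make up a space of dimension greater than $mc_0N^{m-1}$.

Order tuples of indices lexicographically, comparing the last entries first. The \emph{leading tuple} of a nonzero form is the largest tuple with a nonzero coefficient. The number of distinct leading tuples in a space of forms equals its dimension, and a given index lies in at most $N^{m-1}$ tuples. So we can choose, one after another, $c_0$ forms $f_\omega$ with pairwise disjoint leading tuples.

We now construct $S_j$, $Q_j$, $g_j$, $\alpha_j$ and $a^j$ for $j=1,\dots,m$. Suppose that at the start of step $j$ there are $c_{j-1}$ classes $\omega\in K'$ for which the forms
$$f_\omega(a^1,\dots,a^{j-1},\,\cdot\,,\dots,\,\cdot\,)$$
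are nonzero and have pairwise disjoint leading tuples $(i_j(\omega),\dots,i_m(\omega))$. We have just arranged this for $j=1$.

Let $S_j\subset I_j$ be the set of the indices $i_j(\omega)$. In the form attached to $\omega$, the coefficient of $(i_{j+1}(\omega),\dots,i_m(\omega))$ is a linear form $\ell_\omega$ in the $j$-th argument, with leading index $i_j(\omega)$. Thus the $\ell_\omega$ are linearly independent on $k^{S_j}$. Apply Proposition \ref{step} to these forms, the letter $x_j$, the classes $\Theta$, and the map already constructed on
$$P=X'^T\times Q_1\times\cdots\times Q_{j-1}.$$
This is allowed because $\dim H^{\le r}(P)\le b^{t+r}$. We obtain $Q_j$, $g_j$, $\alpha_j$ and $a^j\in k^{S_j}\subset k^{I_j}$, with $\ell_\omega(a^j)\ne0$ for $c_j$ of the classes $\omega$. For these classes, substituting $a^j$ leaves a form with leading tuple $(i_{j+1}(\omega),\dots,i_m(\omega))$. So the induction continues.

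After step $m$ we have a class $\omega\in K'$ with $f_\omega(a^1,\dots,a^m)\ne0$. Put $S=\bigcup S_j$, $Q=\prod Q_j$ and $g=\prod g_j$. Part (1) of Proposition \ref{step}, applied $m$ times, gives the assertion about $\Theta$.

Since $\omega$ involves no index in $T$, its pull-back comes from $Q$. Each monomial of $\omega$ has exactly $m$ indices, and each $\alpha_j$ has positive degree. So a monomial pairs nontrivially with $\alpha_1\times\cdots\times\alpha_m$ only if it has exactly one index in each $S_j$. Part (2) now gives
$$\langle g^*\omega,\alpha_1\times\cdots\times\alpha_m\rangle=\pm f_\omega(a^1,\dots,a^m)\ne0,$$
which completes the proof.
\end{proof}

\section{The Main Result}\label{sec-main}

We keep the notation of Section \ref{sec-powers}. The results so far combine to give the carriers we need.

\begin{Prop}\label{carrier}
Let $T$, $\Theta$, $S$ and $\omega$ be as in Proposition \ref{test}. On $X^N$, let $M$ be any Koszul complex of $\omega$, and let $R$ be a tensor product of Koszul complexes of the members of $\Theta$. Then
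$$H_*(X^T,R)\to H_*(X^{T\cup S},R\otimes M)$$
is the zero map.
\end{Prop}

\begin{proof}
Since the choice of Koszul complexes is immaterial, we may assume they are restricted from $X'^N$. Both $R$ and $R\otimes M$ are obtained from shifts of $k$ by finitely many cones. By the five lemma, replacing $X$ by $X'$ changes neither homology group.

As $g$ is based, the inclusion $X'^T\subset X'^{T\cup S}$ factors as
$$X'^T\times\{*\}\to X'^T\times Q\to X'^{T\cup S}.$$
Now apply Proposition \ref{vanish}.
\end{proof}

For $U\subset X^N$, let $K^n(U)$ be the kernel of the restriction map $H^n(X^N,k)\to H^n(U,k)$. We first state the theorem for coverings. Admissibility over an arbitrary field is defined by the same conditions (a), (b), (c).

\begin{Th}\label{main}
Let $X$ be a connected finite simplicial complex, let $k$ be any field, and let $q,r\ge0$. There is a constant $C$, depending only on $q$, $r$, $\dim H^{\le r}(X,k)$ and the characteristic of $k$, such that the following holds for every $N\geq1$. If $X^N$ is covered by open sets, no $q+2$ of which have a common point, then one of these sets $U$ satisfies
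\begin{equation}\label{bound}
\dim K^n(U)\le C\,N^{m(n)-1}
\end{equation}
for all admissible $n\le r$ simultaneously.
\end{Th}

\begin{proof}
Extension of scalars does not change these dimensions, so we may assume that $k$ is a prime field. We may also assume $r\geq d$. Put $w=2^{q+1}$ and $u_0=0$, and define
$$u_j=ju_{j-1}+s(ju_{j-1},w),\qquad C=\max_{1\le j\le q+1}C(ju_{j-1},w).$$
Suppose that every member of the covering violates (\ref{bound}) in some admissible degree $n\le r$.

Pass to a finite subcovering $\{U_v\}$. Subdivide $X$ (and $X'$) so finely that every product of closed simplices in $X^N$ lies in some $U_v$. Let $F_v$ be the set of those product cells which lie in $U_v$. The $F_v$ are closed subsets which cover the poset $X^N$.

Let $\mathcal N$ be their nerve, with its vertices ordered and the empty simplex included. For $\sigma\in\mathcal N$, put $F_\sigma=\bigcap_{v\in\sigma}F_v$, with $F_\emptyset=X^N$. Each $\sigma$ has $|\sigma|\le q+1$ vertices. If $v\in\sigma$, then $K^n(F_\sigma)\supset K^n(U_v)$. Hence every $F_\sigma$ with $\sigma\neq\emptyset$ also violates (\ref{bound}) in some admissible degree $n_\sigma\leq r$.

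\medskip\noindent\emph{The carriers.}
By induction on $|\sigma|$, we choose a set $T_\sigma$ of at most $u_{|\sigma|}$ indices, with $T_\tau\subset T_\sigma$ for $\tau\subset\sigma$. For $\sigma\ne\emptyset$ we also choose a class $\omega_\sigma\in K^{n_\sigma}(F_\sigma)$. Start with $T_\emptyset=\emptyset$. If $|\sigma|=j>0$, the set
$$T^\circ_\sigma=\bigcup_{\tau\subsetneq\sigma}T_\tau$$
has at most $ju_{j-1}$ elements. Apply Proposition \ref{test} to $T^\circ_\sigma$, the list of classes $\omega_\tau$ with $\emptyset\ne\tau\subsetneq\sigma$, and the subspace $K^{n_\sigma}(F_\sigma)$. This gives $\omega_\sigma$ and a set $S$. Put $T_\sigma=T^\circ_\sigma\cup S$.

By Proposition \ref{augment}, $\omega_\sigma$ has a Koszul complex $M_\sigma$ on $X^N$ with chain maps $k\to M_\sigma\to k_{F_\sigma}$. Using a fixed total order of the simplices, form
$$R_\sigma=\bigotimes_{\emptyset\ne\tau\subset\sigma}M_\tau,\qquad R^\circ_\sigma=\bigotimes_{\emptyset\ne\tau\subsetneq\sigma}M_\tau ,$$
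where an empty product means $k$. Inserting units gives chain maps $R_\tau\to R_\sigma$ for $\tau\subset\sigma$, compatible with composition. Since $\bigotimes_{\tau\subset\sigma}k_{F_\tau}=k_{F_\sigma}$, we also have chain maps
\begin{equation}\label{toF}
R_\sigma\to k_{F_\sigma},
\end{equation}
which commute with these maps and with the quotient maps $k_{F_\tau}\to k_{F_\sigma}$. Put
$$E_\sigma=C_*(X^{T_\sigma},R_\sigma),\qquad E^\circ_\sigma=C_*(X^{T^\circ_\sigma},R^\circ_\sigma).$$
Then $E_\emptyset=k$. The maps $E_\tau\to E_\sigma$ for $\tau\subsetneq\sigma$ factor compatibly through $E^\circ_\sigma$. By Proposition \ref{carrier}, the map $E^\circ_\sigma\to E_\sigma$ is zero on homology.

\medskip\noindent\emph{Filling.}
We claim that there are chains $z_\sigma\in E_\sigma$ of degree $|\sigma|$ with $z_\emptyset=1$ and
\begin{equation}\label{fill}
\partial z_\sigma=\sum_{i=0}^{j}(-1)^i z_{\sigma\setminus v_i}\qquad\text{for }\sigma=\{v_0<\cdots<v_j\}.
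\end{equation}
Indeed, suppose the chains have been chosen for all proper faces of $\sigma$. The right side of (\ref{fill}) can be formed in $E^\circ_\sigma$. It is a cycle there, since the terms of its boundary cancel in pairs. Its image in $E_\sigma$ is therefore a boundary, which gives $z_\sigma$.

\medskip\noindent\emph{The contradiction.}
Let $G^j=\bigoplus_{|\sigma|=j}C_*(X^N,k_{F_\sigma})$. The \v Cech complex
$$0\to k\to\bigoplus_{|\sigma|=1}k_{F_\sigma}\to\bigoplus_{|\sigma|=2}k_{F_\sigma}\to\cdots$$
is exact, because its value at each cell is the augmented cochain complex of a nonempty simplex. Hence
$$0\to G^0\xrightarrow{\ \delta\ }G^1\xrightarrow{\ \delta\ }\cdots\xrightarrow{\ \delta\ }G^{q+1}\to0$$
is exact, and $\delta$ commutes with $\partial$. By (\ref{toF}) and (\ref{fill}), the $z_\sigma$ give elements $z^j\in G^j$ with $\partial z^{j+1}=\delta z^j$.

By descending induction we find $y^j\in G^j$ with $\delta(z^j-\partial y^j)=0$. Take $y^{q+1}=0$. Given $y^{j+1}$, exactness provides $y^j$ with $z^{j+1}-\partial y^{j+1}=\delta y^j$. Applying $\partial$ gives $\delta z^j=\delta\partial y^j$, as required.

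Since $\delta$ is injective on $G^0$, we conclude that $z^0=\partial y^0$. But $z^0$ is the base point, which is nonzero in $H_0(X^N,k)$.
\end{proof}

We can now pass from coverings to fibres.

\begin{Cor}\label{fibre}
Let $Y$ be a metrizable space of covering dimension at most $q$, and let $f:X^N\to Y$ be continuous. Then $f$ has a fibre $F$ such that, for all admissible $n\le r$,
$$\textup{rank}\big(H^n(X^N,k)\to\check H^n(F,k)\big)\ \ge\ \dim H^n(X^N,k)-C\,N^{m(n)-1}.$$
The right side is $(1-O(1/N))\dim H^n(X^N,k)$.
\end{Cor}

\begin{proof}
Replace $Y$ by the compact space $f(X^N)$. Since $f$ is closed, the inverse images of neighbourhoods of $y$ are cofinal among the neighbourhoods of $f^{-1}(y)$. By the continuity of \v Cech cohomology, $y$ has an open neighbourhood $V_y$ such that every class in $H^{\le r}(X^N)$ which vanishes on $f^{-1}(y)$ vanishes on $f^{-1}(V_y)$.

Refine $\{V_y\}$ to an open covering in which no $q+2$ sets meet, and apply Theorem \ref{main} to its inverse image. The resulting set $U$ lies in some $f^{-1}(V_y)$, and $F=f^{-1}(y)$ has the required property. The last assertion holds because $\dim H^n(X^N,k)$ is a polynomial in $N$ of degree $m(n)$.
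\end{proof}

\begin{Rem}
Conditions (b) and (c) enter only through Proposition \ref{spherical}. We do not know whether Theorem \ref{main} holds in characteristic zero in the degrees which satisfy neither. It does not follow by reduction modulo a large prime $p$, because our constant depends on $p$.
\end{Rem}

\section{Examples}

\begin{Ex}[Products of spheres]
Let $X=S^d$, with $d$ of either parity, and let $k$ be any field. By Corollary \ref{fibre}, every map $(S^d)^N\to\r^q$ has a fibre on which the restriction of $H^{md}$ has rank at least
$$\binom Nm-CN^{m-1}.$$
The map given by height functions on the first $q$ factors has rank at most $\binom{N-q}{m}$ on every fibre. So the exponent $m-1$ is best possible for every $q\ge1$.

For an arbitrary $X$, projection onto one factor shows in the same way that the exponent in (\ref{bound}) is best possible whenever $q\ge\dim X$.
\end{Ex}

\begin{Ex}[Projective spaces and Kaehler manifolds]
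The powers of $\r P^2$ have no rational cohomology in positive degrees, but Corollary \ref{fibre} applies to them in every degree over $\f_2$. In degree one, it says that every map $(\r P^2)^N\to\r^q$ has a fibre which kills only a subspace of $H^1((\r P^2)^N,\f_2)$ of dimension bounded in terms of $q$.

Simply connected compact Kaehler manifolds are formal \cite{DGMS}. So the corollary holds for their powers in every degree and over every field. The same is true for any $X$ with positive first Betti number, such as a Riemann surface of positive genus, since then $d=1$.
\end{Ex}

\begin{Ex}[Direct powers of groups]
Let $\Gamma$ be a group with a finite classifying complex $X$. Suppose $G=\Gamma^N$ acts simplicially on a contractible complex $Z$ of dimension $q$. We claim that some simplex has a stabilizer $G_s$ with
$$\dim\ker\big(H^n(G,k)\to H^n(G_s,k)\big)\le CN^{m(n)-1}$$
for all admissible $n\le r$.

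Choose an equivariant map $\varphi$ from the universal cover of $X^N$ to $Z$. For a simplex $s$ of $Z$, let $V_s$ be the open star of its barycentre in the barycentric subdivision. Distinct simplices of the same dimension give disjoint stars. So the sets $\varphi^{-1}(V_s)/G_s$, one for each orbit of simplices, form an open covering of $X^N$ in which no $q+2$ sets meet. The inclusion of $\varphi^{-1}(V_s)/G_s$ lifts to the covering space of $X^N$ with fundamental group $G_s$, which is a classifying space for $G_s$. The claim now follows from Theorem \ref{main}.
\end{Ex}

\end{document}
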